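\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lE}{\mathbb{E}^{\log}}
\newcommand{\Krat}{\mathcal{K}_{\mathrm{rat}}}
\newcommand{\Eig}{\operatorname{Eig}}
\newcommand{\HP}{\operatorname{HP}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\wt}{\widetilde}

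\title{\bfseries Spectrum and Orthogonality of Bounded Multiplicative Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the spectral type of the logarithmic Furstenberg systems of arbitrary bounded multiplicative functions: it consists of a rational discrete part and a Lebesgue part of infinite multiplicity, the latter possibly absent. We use this to characterize the topological dynamical systems that are locally orthogonal, for logarithmic averages, to every bounded multiplicative function. They are the systems of zero entropy whose measurable eigenvalues form a Lebesgue null set containing no nontrivial root of unity.
\end{abstract}

\section{Introduction}

Let $\U$ be the closed unit disc, $\T=\R/\Z$ and $e(\alpha)=e^{2\pi i\alpha}$. In this article a \emph{multiplicative function} is a map $f\colon\N\to\U$ with $f(mn)=f(m)f(n)$ for coprime $m,n$, extended by zero to $\Z$. We write $\E_{n\le N}$ for the uniform average on $\{1,\dots,N\}$ and $\lE_{n\le N}$ for the average with weights proportional to $1/n$. Multiplicative functions $f_1,\dots,f_\ell$ define a point $\omega_f=(f_1(n),\dots,f_\ell(n))_{n\in\Z}$ of the space $\Omega=(\U^\ell)^\Z$, on which the shift $T$ acts. If $\mu$ is a weak$^*$ limit point of $\lE_{n\le N}\delta_{T^n\omega_f}$, we call $(\Omega,\mu,T)$ a \emph{Furstenberg system} of $f_1,\dots,f_\ell$. A \emph{shifted product} is a sequence $a(n)=f_1(n+h_1)\cdots f_\ell(n+h_\ell)$ with $h_j\in\Z$. We say that $\alpha\in\T$ is an \emph{eigenvalue} of a measure-preserving system if $\phi\circ T=e(\alpha)\phi$ for some nonzero $\phi\in L^2$, and we let $\Krat$ be the closed span of the eigenfunctions with rational eigenvalue.

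Daboussi proved that every multiplicative function is orthogonal to every irrational rotation (see \cite{DD}). The criterion of K\'atai \cite{Katai} and of Bourgain, Sarnak and Ziegler \cite{BSZ} extends this to many other systems, and Sarnak \cite{Sarnak} conjectured that for the M\"obius function zero entropy is enough. Building on Tao \cite{Tao} and on Tao and Ter\"av\"ainen \cite{TT}, Frantzikinakis and Host \cite{FH18,FH21} proved that every Furstenberg system is a factor of a system with no irrational eigenvalue whose ergodic components are products of infinite-step nilsystems and Bernoulli systems. Furstenberg systems need not be ergodic, and that theorem says little about how the eigenvalues vary from one component to another. It therefore leaves two problems open: to find the spectral type of Furstenberg systems, and to decide which dynamical systems are orthogonal to all multiplicative functions. Our first theorem solves the first problem.

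\begin{theorem}\label{thm:A}
Let $(\Omega,\mu,T)$ be a Furstenberg system of any multiplicative functions $f_1,\dots,f_\ell$. In the decomposition
\[
L^2(\mu)=\Krat\oplus\Krat^\perp,
\]
either the second summand is trivial or $T$ has infinite Lebesgue spectrum on it. In particular, there is no singular continuous spectrum.
\end{theorem}

For the second problem, let $(Y,S)$ be a \emph{topological system}, that is, a homeomorphism of a compact metric space. A function $g\in C(Y)$ is \emph{centered} if $\int g\,d\nu=0$ for every invariant probability measure $\nu$. A bounded sequence $a$ is \emph{locally orthogonal} to $g$ if
\begin{equation}\label{eq:LO}
\lim_{H\to\infty}\limsup_{N\to\infty}\ \lE_{n\le N}\ \sup_{y\in Y}\bigl|\E_{h\le H}\,a(n+h)\,g(S^hy)\bigr|=0 .
\end{equation}
This is the logarithmic form of the strong MOMO property of \cite{AKLR} (see \cite{KLRT}). It implies that $\lE_{n\le N}\,a(n)g(S^ny)\to0$ uniformly in $y$. Put
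\[
\Eig(Y,S)=\{\alpha\in\T:\ \alpha\text{ is an eigenvalue of }(Y,\nu,S)\text{ for some ergodic measure }\nu\}.
\]
This set is Borel by Lemma \ref{lem:eig}. Our main result is the following.

\begin{theorem}\label{thm:B}
For a topological system $(Y,S)$, the following are equivalent.
\begin{enumerate}[(i)]
\item Every multiplicative function is locally orthogonal to every centered $g\in C(Y)$.
\item Every shifted product of multiplicative functions is locally orthogonal to every centered $g\in C(Y)$.
\item The system has zero topological entropy, and $\Eig(Y,S)$ has Lebesgue measure zero and contains no nonzero rational.
\end{enumerate}
\end{theorem}

The closest earlier result is that of Frantzikinakis and Host \cite{FH21}, who proved orthogonality of shifted products to zero entropy weights with \emph{countably many} ergodic components, all totally ergodic. Theorem \ref{thm:B} identifies what should replace countability. We stress that neither theorem assumes any aperiodicity. They cover, for instance, the counterexamples of Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT} to the original form of Elliott's conjecture, whose Furstenberg systems can be nonergodic unipotent systems \cite{GLR,FLR}. These functions are the reason why the measure zero condition in (iii) is necessary.

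The proofs rest on an idea of Hern\'andez \cite{Her}, who showed that a nonergodic nilsystem has only discrete and Lebesgue spectrum. He observed that, in a nilsystem with translation $\tau$, the eigenvalues of the ergodic component through $g\Gamma$ are values of characters at $g^{-1}\tau g$. They are thus polynomials in the coordinates of $g$, and a nonconstant polynomial has an absolutely continuous distribution. We apply this to the nilmanifolds of arithmetic progressions, on which the shift is a nonergodic nilsystem, and transport the conclusion to multiplicative functions through the identities of \cite{FH18,FH21}.

We record three consequences. Call $f$ \emph{strongly aperiodic} if, for every Dirichlet character $\chi$, the quantity $\min_{|t|\le N}\sum_{p\le N}(1-\operatorname{Re}f(p)\chi(p)p^{-it})/p$ tends to infinity with $N$. The M\"obius and Liouville functions are examples.

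\begin{corollary}\label{cor:sarnak}
Let $(Y,S)$ have zero entropy. Suppose that for each invariant measure there is a Lebesgue null set containing the eigenvalues of almost every ergodic component. Then every strongly aperiodic multiplicative function is locally orthogonal to every $g\in C(Y)$.
\end{corollary}

The logarithmic Sarnak conjecture was proved for systems with countably many ergodic measures in \cite{FH18}, and for systems with almost countable spectrum by Huang, Tan and Xu \cite{HTX}; see also \cite[Theorem 1.5]{ADKL}. Corollary \ref{cor:sarnak} passes from countable sets to null sets. The next corollary does the same for a result of Kanigowski, Lema\'nczyk, Richter and Ter\"av\"ainen \cite[Section 1.4]{KLRT}, which concerns the Liouville function and countable $C$.

\begin{corollary}\label{cor:poly}
Let $t\in\N$ and let $C\subseteq\T\setminus\Q$ be a closed null set. For every shifted product $a$,
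\[
\lim_{H\to\infty}\limsup_{N\to\infty}\ \lE_{n\le N}\ \sup_{\alpha\in C,\ \deg Q<t}\bigl|\E_{h\le H}\,a(n+h)\,e(\alpha h^t+Q(h))\bigr|=0,
\]
where $Q$ ranges over real polynomials.
\end{corollary}

\begin{corollary}\label{cor:RL}
Let $a,b$ be shifted products of $f_1,\dots,f_\ell$, and let $(N_k)$ be a sequence along which a Furstenberg system of these functions is defined. There are numbers $c_r$ with $\sum_{r\in\Q/\Z}|c_r|<\infty$ such that
\[
\lim_{k\to\infty}\lE_{n\le N_k}\,a(n+m)\overline{b(n)}=\sum_{r\in\Q/\Z}c_r\,e(mr)+o(1)\qquad\text{as }|m|\to\infty .
\]
\end{corollary}

Corollary \ref{cor:RL} follows at once from Theorem \ref{thm:A} and the Riemann--Lebesgue lemma. All our results concern logarithmic averages, and we make no claim for Ces\`aro averages.

\section{Preliminaries}

\subsection{Background from spectral theory}

A \emph{system} $(X,\mu,T)$ is an invertible probability-preserving transformation of a compact metric space with its Borel $\sigma$-algebra. We write $TF=F\circ T$, and $\mathcal I$ denotes the invariant $\sigma$-algebra. The spectral measure $\sigma_F=\sigma_F^\mu$ of $F\in L^2(\mu)$ is defined by $\langle T^nF,F\rangle=\int_\T e(n\alpha)\,d\sigma_F(\alpha)$. We let $m_\T$ be Lebesgue measure. \emph{Infinite Lebesgue spectrum} means unitary equivalence to a countably infinite sum of copies of multiplication by $e(\alpha)$ on $L^2(m_\T)$. We use the following standard facts.

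\begin{enumerate}[(S1)]
\item For a Borel set $E\subseteq\T$, the set $\{F:\sigma_F(E)=0\}$ is a closed subspace of $L^2(\mu)$.
\item If $\mu=\int\mu_z\,dz$ with each $\mu_z$ invariant, then $\sigma_F^\mu=\int\sigma_F^{\mu_z}\,dz$. Applying this to a countable dense set of continuous functions, we see that if $\sigma_F(E)=0$ for all $F$, then almost every ergodic component has no eigenvalue in $E$.
\item If $\rho\ll\mu$ are both invariant, then $w=d\rho/d\mu$ is invariant and $F\mapsto F\sqrt w$ embeds $L^2(\rho)$ equivariantly in $L^2(\mu)$. A property of almost every ergodic component of $\mu$ also holds for almost every ergodic component of $\rho$.
\item Let $U$ be a unitary operator with absolutely continuous spectrum on a separable space. Suppose that there are mutually orthogonal cyclic subspaces of spectral types $m_\T|_{E_k}$, $k\in\N$, and that almost every point lies in infinitely many $E_k$. Then $U$ has infinite Lebesgue spectrum. This applies in particular if $U$ has infinite Lebesgue spectrum on some invariant subspace.
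\end{enumerate}

We call a Borel set $E\subseteq\T$ \emph{thin} if $m_\T(E)=0$ and $E$ contains no rational. The spectrum on $\Krat^\perp$ is absolutely continuous exactly when $\sigma_F(E)=0$ for all $F\in L^2(\mu)$ and all thin $E$.

\subsection{Background from nilsystems}\label{sec:nil}

A \emph{nilsystem} is the translation $T_\tau$ by an element $\tau\in G$ on $X=G/\Gamma$, with Haar measure $m_X$. Here $G$ is a nilpotent Lie group, not necessarily connected, and $\Gamma$ is discrete and cocompact. We may assume that the identity component $G^\circ$ is simply connected. Then $\exp\colon\mathfrak g\to G^\circ$ is a diffeomorphism, the group law is polynomial in exponential coordinates, and the $\Q$-span of $\log(\Gamma\cap G^\circ)$ is a rational structure on $\mathfrak g$. We write $e_X$ for the identity coset. The next two facts can be found in \cite{Leibman} and \cite[Chapters 10 and 11]{HK18}.

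\begin{enumerate}[(N1)]
\item The orbit closure $O_x$ of any $x\in X$ is a uniquely ergodic nilsystem, and $m_X=\int m_{O_x}\,dm_X(x)$ is the ergodic decomposition. The set $O_x$ has finitely many connected components, say $r$. They are subnilmanifolds, $T_\tau$ permutes them cyclically, and every positive power of $T_\tau^r$ is uniquely ergodic on each of them.
\item If $T_\tau$ is ergodic and $G=\langle G^\circ,\tau\rangle$, then every eigenfunction is a constant multiple of a character of $G/[G,G]\Gamma$.
\end{enumerate}

\begin{theorem}[Ackelsberg, Richter and Shalom {\cite[Theorem 1.4]{ARS}}]\label{thm:ARS}
In an ergodic nilsystem, the orthocomplement of the eigenfunctions is trivial or has infinite Lebesgue spectrum.
\end{theorem}

Let $\mathcal Z_s$ be the Host--Kra factors of a system and let $\mathcal Z_\infty=\bigvee_s\mathcal Z_s$. For an ergodic system, $\mathcal Z_1$ is the Kronecker factor and $\mathcal Z_s$ is an inverse limit of nilsystems \cite{HK05}. An ergodic \emph{infinite-step nilsystem} is an inverse limit of ergodic nilsystems of any steps. This class is closed under taking factors \cite[Appendix A]{FH18}.

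\subsection{Background from systems of arithmetic progressions}

Let $(X,\mu,T)$ be a system, let $\PP$ be the set of primes, and let $\wt T$ be the shift on $X^\Z$. Following \cite{FH18}, define $\wt T$-invariant measures $\underline\mu$ and $\wt\mu$ on $X^\Z$ by
\begin{align*}
\int\prod_{|j|\le m}F_j(x_j)\,d\underline\mu&=\E_{n\in\N}\int\prod_{|j|\le m}T^{nj}F_j\,d\mu,\\
\int\prod_{|j|\le m}F_j(x_j)\,d\wt\mu&=\E_{p\in\PP}\int\prod_{|j|\le m}T^{pj}F_j\,d\mu,
\end{align*}
for $F_j\in L^\infty(\mu)$. An average over an infinite set means the limit of the averages over its initial segments. Under either measure each coordinate has law $\mu$. The limits exist by \cite{HK05} and \cite{FHK,GT,GTZ}, and one has
\begin{equation}\label{eq:W}
\E_{p\in\PP}\int\prod_{|j|\le m}T^{pj}F_j\,d\mu=\lim_{W\to\infty}\E_{k\le W,\,(k,W)=1}\ \E_{n\in\N}\int\prod_{|j|\le m}T^{(Wn+k)j}F_j\,d\mu,
\end{equation}
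where $W$ runs through the products of initial segments of $\PP$ (see \cite[Section 4]{FH18}). If $\mu$ is ergodic, replacing each $F_j$ by $\E(F_j\mid\mathcal Z_\infty)$ does not change the inner limit on the right \cite{HK05,HK18}. Hence it does not change the left side either.

Suppose now that $X=G/\Gamma$ is an ergodic $s$-step nilsystem with $G=\langle G^\circ,\tau\rangle$, which is no loss of generality. Let $(G_i)$ be the lower central series, with $G_0=G_1=G$. The sequences $j\mapsto g_0g_1^{j}g_2^{\binom j2}\cdots g_s^{\binom js}$ with $g_i\in G_i$ form a nilpotent Lie group $\HP(G)$, in which $\HP(\Gamma)=\HP(G)\cap\Gamma^\Z$ is discrete and cocompact. The nilmanifold $\underline X=\HP(G)/\HP(\Gamma)$ embeds in $X^\Z$, and $\underline{m_X}$ is its Haar measure (see \cite{Ziegler}, \cite[Section 5]{BHK} and \cite[Section 4]{FH18}). The shift is an automorphism of $\HP(G)$ preserving $\HP(\Gamma)$, and the semidirect product $\HP(G)\rtimes\Z$ is nilpotent (see \cite[Section 3]{Leibman}). Writing $\underline X=(\HP(G)\rtimes\Z)/(\HP(\Gamma)\rtimes\Z)$, we see that
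\begin{equation}\label{eq:HP}
(\underline X,\underline{m_X},\wt T)\ \text{ is a nilsystem, in general not ergodic.}
\end{equation}

We call an ergodic system \emph{nil-Bernoulli} if it is isomorphic to the product of an infinite-step nilsystem and a Bernoulli system, either of which may be trivial. We need three results of Frantzikinakis and Host.

\begin{theorem}[{\cite[Section 3]{FH18}}]\label{thm:FHstructure}
For every system $(X,\mu,T)$, the system $(X^\Z,\wt\mu,\wt T)$ has no irrational eigenvalue, and almost all of its ergodic components are nil-Bernoulli.
\end{theorem}

\begin{theorem}[{\cite[Section 3]{FH18}}]\label{thm:FHdisjoint}
Let $\lambda$ be a joining of a nil-Bernoulli system $(X,\rho,T)$ and an ergodic zero entropy system $(Y,\nu,S)$. Let $F\in L^\infty(\rho)$ and $g\in L^\infty(\nu)$.
\begin{enumerate}[(a)]
\item If the systems have no common irrational eigenvalue and $F\perp\Krat$, then $\int F\otimes g\,d\lambda=0$.
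\item If they have no common nonzero eigenvalue, then $\lambda=\rho\times\nu$.
\end{enumerate}
\end{theorem}

For $\omega\in\Omega$ and $p\in\N$ put $D_p\omega=(\omega(pj))_{j\in\Z}$.

\begin{theorem}[{\cite[Section 3]{FH21}}]\label{thm:FHidentity}
For every Furstenberg system $(\Omega,\mu,T)$ there is $d\in\N$ such that
\[
\int F\,d\mu=\E_{p\in\PP,\ p\equiv1\,(d)}\int F\circ D_p\,d\mu\qquad\text{for all }F\in C(\Omega).
\]
\end{theorem}

In \cite{FH21} this is stated for monomials in the coordinates and their conjugates. The form above follows by uniform approximation. The next consequence also comes from \cite{FH21}.

\begin{corollary}\label{cor:factor}
Let $(\Omega,\mu,T)$ be a Furstenberg system and define $\pi\colon\Omega^\Z\to\Omega$ by $\pi((x_j)_j)=(x_j(0))_j$. There is a $\wt T$-invariant probability measure $\rho\ll\wt\mu$ such that $\pi$ is a factor map from $(\Omega^\Z,\rho,\wt T)$ onto $(\Omega,\mu,T)$.
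\end{corollary}

\begin{proof}
We have $\pi\circ\wt T=T\circ\pi$ and $\int F\circ\pi\,d\wt\mu=\E_{p\in\PP}\int F\circ D_p\,d\mu$ for $F\in C(\Omega)$. The primes $p\equiv1\pmod d$ have relative density $1/\varphi(d)$, so Theorem \ref{thm:FHidentity} gives $\mu\le\varphi(d)\,\pi_*\wt\mu$. The density $w=d\mu/d\pi_*\wt\mu$ is invariant, and we take $\rho=(w\circ\pi)\,\wt\mu$.
\end{proof}

\section{Spectrum of systems of arithmetic progressions}

In this section we show that the spectral measures of $(X^\Z,\wt\mu,\wt T)$ vanish on thin sets. We start with the part of \cite[Theorem 1.2]{Her} that we need. We include a proof, which follows the idea of \cite{Her} but uses a countability argument in place of the description of generic orbits.

\begin{proposition}\label{prop:nil}
Let $(X=G/\Gamma,m_X,T_\tau)$ be a nilsystem. There is a countable set $A\subseteq\T$ such that $\sigma_F(E)=0$ for all $F\in L^2(m_X)$ and all Borel null sets $E\subseteq\T\setminus A$.
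\end{proposition}

\begin{proof}
Choose finitely many elements $c\in G$ such that the sets $G^\circ c\,e_X$ are the connected components of $X$. Fix one of them and put $g_\xi=\exp(\xi)c$ for $\xi\in\mathfrak g$. For $r\in\N$ and $\gamma\in\Gamma$ we have
\[
g_\xi^{-1}\tau^rg_\xi\gamma^{-1}=\exp\bigl(-\Ad(c^{-1})\xi\bigr)\exp\bigl(\Ad(c^{-1}\tau^r)\xi\bigr)\cdot c^{-1}\tau^rc\gamma^{-1}.
\]
This element lies in $G^\circ$ either for all $\xi$ or for none. In the first case, for each rational linear functional $\ell$ on $\mathfrak g$, the function
\[
P_{c,r,\gamma,\ell}(\xi)=\ell\bigl(\log(g_\xi^{-1}\tau^rg_\xi\gamma^{-1})\bigr)
\]
is a polynomial. There are countably many of these polynomials.

We claim that if $\alpha$ is an eigenvalue of $O_x$, where $x=g_\xi e_X$, then
\begin{equation}\label{eq:eigpoly}
r\alpha=P_{c,r,\gamma,\ell}(\xi)\pmod 1\qquad\text{for some }r,\gamma,\ell.
\end{equation}
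Translation by $g_\xi^{-1}$ identifies $O_x$ with the orbit closure $O$ of $e_X$ under $\tau'=g_\xi^{-1}\tau g_\xi$. Let $r$ be the number of components of $O$. The component containing $e_X$ is $He_X$, where $H\subseteq G^\circ$ is closed and connected and $H\cap\Gamma$ is cocompact in $H$. This component is invariant under $\tau'^r$, so $\tau'^r=h\gamma$ with $h\in H$ and $\gamma\in\Gamma$. Moreover $\gamma H\gamma^{-1}e_X=He_X$, and comparing tangent spaces at $e_X$ shows that $\gamma$ normalizes $H$.

Thus $\tau'^r$ acts on $H/(H\cap\Gamma)$ by $u\mapsto h\gamma u\gamma^{-1}$. This is the ergodic translation by $(h,1)$ on $(H\rtimes\Z)/((H\cap\Gamma)\rtimes\Z)$, where $\Z$ acts through conjugation by $\gamma$. The group $H\rtimes\Z$ is nilpotent because it embeds in $G\times\Z$. The restriction to $He_X$ of an eigenfunction of $O$ with eigenvalue $\alpha$ is an eigenfunction of $\tau'^r$ with eigenvalue $r\alpha$. By (N2), $e(r\alpha)=\chi(h)$ for a continuous character $\chi$ of $H$ that is trivial on $H\cap\Gamma$. Write $\chi\circ\exp=e\circ\ell$ with $\ell$ linear on the Lie algebra of $H$. This algebra is spanned by $\log(H\cap\Gamma)$, where $\ell$ takes integer values. So $\ell$ extends to a rational functional on $\mathfrak g$. Since $h=g_\xi^{-1}\tau^rg_\xi\gamma^{-1}$, the claim follows.

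Let $A$ be the countable set of those $\alpha$ for which $r\alpha$ is the value modulo $1$ of some \emph{constant} polynomial $P_{c,r,\gamma,\ell}$. Let $E\subseteq\T\setminus A$ be a Borel null set. A nonconstant polynomial is a submersion outside a null set, so it pulls null sets back to null sets. As each $rE$ is null, \eqref{eq:eigpoly} shows that for almost every $\xi$ the system $O_{g_\xi e_X}$ has no eigenvalue in $E$. The map $\xi\mapsto g_\xi e_X$ is a smooth covering of a component of $X$. Hence $O_x$ has no eigenvalue in $E$ for $m_X$-almost every $x$.

For such $x$, Theorem \ref{thm:ARS} shows that all spectral measures of $O_x$ vanish on $E$. We conclude by (N1) and (S2).
\end{proof}

Next we compare prime steps with integer steps; see also \cite[Section 4]{FH18}.

\begin{lemma}\label{lem:primes}
If $(X,\mu,T)$ is an ergodic nilsystem, then $\wt\mu\ll\underline\mu$.
\end{lemma}

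\begin{proof}
Let $R$ be the translation of $\underline X$ by $(\tau^j)_{j\in\Z}\in\HP(G)$. For $x\in X$ let $x^\Delta\in\underline X$ be the constant sequence, so that $R^nx^\Delta=(T^{nj}x)_j$. Let $m_x$ be the Haar measure on the $R$-orbit closure of $x^\Delta$, and let $r=r(x)$ be the number of its components. For $i\in\Z/r\Z$ let $m_{x,i}$ be the Haar measure on the component containing $R^ix^\Delta$. By (N1),
\[
\underline\mu=\int m_x\,d\mu(x),\qquad \E_{n\in\N}\,\delta_{R^{Wn+k}x^\Delta}=\E_{n\in\N}\,m_{x,Wn+k}.
\]
Once every prime factor of $r$ divides $W$, the integers coprime to $W$ are equidistributed in $(\Z/r\Z)^\times$. For such $W$, the average of the second expression over $k\le W$ coprime to $W$ equals
\[
\kappa_x:=\E_{i\in(\Z/r\Z)^\times}m_{x,i}\le r\,m_x .
\]
By \eqref{eq:W} and dominated convergence, $\wt\mu=\int\kappa_x\,d\mu(x)$. A Borel set that is null for $\underline\mu$ is null for almost every $m_x$, hence for almost every $\kappa_x$, hence for $\wt\mu$.
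\end{proof}

\begin{theorem}\label{thm:AP}
Let $(X,\mu,T)$ be any system and let $E\subseteq\T$ be thin. Then $\sigma_F(E)=0$ for every $F\in L^2(\wt\mu)$.
\end{theorem}

\begin{proof}
Suppose first that $X$ is an ergodic nilsystem. By \eqref{eq:HP} and Proposition \ref{prop:nil}, every spectral measure of $(X^\Z,\underline\mu,\wt T)$ is the sum of an atomic measure and an absolutely continuous one. By Lemma \ref{lem:primes} and (S3), the same holds for $\wt\mu$. The atoms are rational by Theorem \ref{thm:FHstructure}, so the theorem holds in this case.

Suppose next that $\mu$ is ergodic. By (S1) we may take $F=\prod_{|j|\le m}F_j(x_j)$ with $|F_j|\le1$. Put $F_j'=\E(F_j\mid\mathcal Z_\infty)$ and $F'=\prod_{|j|\le m}F'_j(x_j)$. For $|n|>2m$, the functions $\wt T^nF$ and $\overline F$ depend on disjoint sets of coordinates. The remark after \eqref{eq:W} then gives
\[
\langle\wt T^nF,F\rangle=\langle\wt T^nF',F'\rangle\qquad(|n|>2m).
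\]
So $\sigma_F-\sigma_{F'}$ is a trigonometric polynomial times $m_\T$, and $\sigma_F(E)=\sigma_{F'}(E)$.

Given $\varepsilon>0$, the Host--Kra theorem provides a nilsystem factor $\theta\colon(X,\mu)\to(X',\mu')$ and functions $F_j''$ on $X'$ with $|F_j''|\le1$ and $\|F_j'-F_j''\circ\theta\|_{L^2(\mu)}\le\varepsilon$. Since each coordinate has law $\mu$, the function $F''=\prod_{|j|\le m}F''_j(\theta x_j)$ satisfies $\|F'-F''\|_{L^2(\wt\mu)}\le(2m+1)\varepsilon$. Applying $\theta$ in each coordinate maps $\wt\mu$ to $\wt{\mu'}$, so $\sigma_{F''}(E)=0$ by the first case. By (S1), $\sigma_{F'}(E)=0$.

Finally, let $\mu=\int\mu_z\,dz$ be the ergodic decomposition of an arbitrary system. Dominated convergence gives $\wt\mu=\int\wt{\mu_z}\,dz$, and the result follows from (S2).
\end{proof}

\section{Spectrum of Furstenberg systems}

The following example shows why Theorem \ref{thm:FHstructure} alone does not determine the spectral type.

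\begin{example}\label{ex:twist}
Let $T(x,y)=(x,y+x)$ on $\T^2$, with the measure $\eta\times m_\T$ for a continuous probability measure $\eta$. Almost every ergodic component is an irrational rotation, and the system has no nonzero eigenvalue. Yet the function $e(y)$ has spectral measure $\eta$, which may be singular. Theorem \ref{thm:AP} excludes all such singular $\eta$ from Furstenberg systems. The case $\eta=m_\T$ cannot be excluded, as the proof of Lemma \ref{lem:MRT} shows.
\end{example}

Throughout this section $(\Omega,\mu,T)$ is a Furstenberg system. By Corollary \ref{cor:factor}, (S3) and Theorem \ref{thm:AP},
\begin{equation}\label{eq:ac}
T\text{ has absolutely continuous spectrum on }\Krat^\perp .
\end{equation}
It remains to find the multiplicity. As in \cite{Her}, we treat $L^2(\mathcal Z_1)^\perp$ and $L^2(\mathcal Z_1)$ separately.

\subsection{The uniform component}

\begin{proposition}\label{prop:uniform}
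If $L^2(\mathcal Z_1)^\perp$ is nontrivial, then $T$ has infinite Lebesgue spectrum on it.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:factor} and Theorem \ref{thm:FHstructure}, almost every ergodic component $\mu_z$ is a factor of a product $Z\times B$, with $Z$ an infinite-step nilsystem and $B$ Bernoulli. Let $V_z\subseteq L^2(\mu_z)$ be the orthocomplement of the eigenfunctions. We claim that $V_z$ is trivial or has infinite Lebesgue spectrum.

The continuous part of $L^2(Z)$ is absolutely continuous by Theorem \ref{thm:ARS} and (S1). So is $L^2(Z)\otimes L^2_0(B)$, since $B$ has Lebesgue spectrum on its functions of mean zero. Hence $V_z$ is absolutely continuous. If $\mu_z$ has positive entropy, it has a nontrivial Bernoulli factor by Sinai's theorem. If it has zero entropy, it is a factor of the Pinsker factor $Z$ of $Z\times B$, and so is an infinite-step nilsystem. In that case either $V_z$ is trivial, or some nilsystem factor of $\mu_z$ does not have discrete spectrum and Theorem \ref{thm:ARS} applies to it. Thus a nontrivial $V_z$ always contains a subspace with infinite Lebesgue spectrum, and the claim follows from (S4).

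By \cite[Corollary 3.3]{CFH}, $\E_\mu(F\mid\mathcal Z_1)=0$ if and only if the same holds in almost every ergodic component. So $L^2(\mathcal Z_1)^\perp$ is the direct integral of the spaces $V_z$. A direct integral of representations that are all equivalent to a fixed one is a multiple of that representation \cite[Section 8.1]{Dixmier}. Applying this on the set where $V_z\ne\{0\}$ finishes the proof.
\end{proof}

\subsection{The component of order one}

\begin{proposition}\label{prop:orderone}
If $L^2(\mathcal Z_1)\ne\Krat$, then $T$ has infinite Lebesgue spectrum on $\Krat^\perp$.
\end{proposition}

\begin{proof}
By \cite[Theorem 5.2]{FHw}, the space $L^2(\mathcal Z_1)$ is spanned by functions $\psi\phi$ of the following kind: $\psi$ is bounded and invariant, $|\phi|$ is the indicator of an invariant set $B$, and $T\phi=e(\alpha)\phi$ for an invariant function $\alpha\colon\Omega\to\T$. If $\alpha$ is rational almost everywhere on $B$, then $\psi\phi\in\Krat$. So, after shrinking $B$, we find such a $\phi$ with $\mu(B)>0$ and $\alpha$ irrational on $B$.

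The measure $\sigma_\phi=\alpha_*(\mu|_B)$ gives no mass to the rationals, so it is absolutely continuous by \eqref{eq:ac}. It is therefore equivalent to $m_\T|_D$ for a $\sigma$-compact set $D$ of positive measure. For $k\ge1$, the spectral measure of $\phi^k$ is the image of $\sigma_\phi$ under multiplication by $k$, which is equivalent to $m_\T|_{kD}$. In particular $\phi^k\in\Krat^\perp$.

For $j\ge1$ we have $\E(\phi^j\mid\mathcal I)=e(j\alpha)\E(\phi^j\mid\mathcal I)$, and so $\E(\phi^j\mid\mathcal I)=0$. Hence $\langle T^n\phi^k,\phi^l\rangle=\int e(nk\alpha)\phi^{k-l}\,d\mu=0$ for $k>l$ and all $n$. The cyclic subspaces generated by the $\phi^k$ are thus mutually orthogonal.

Multiplication by $k$ maps an interval of length $1/k$ onto $\T$. Centering this interval at a density point of $D$, we get $m_\T(kD)\to1$. So almost every point lies in infinitely many of the sets $kD$, and (S4) applies.
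\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We have $\Krat\subseteq L^2(\mathcal Z_1)$. If the inclusion is strict, apply Proposition \ref{prop:orderone}. Otherwise $\Krat^\perp=L^2(\mathcal Z_1)^\perp$, and we apply Proposition \ref{prop:uniform}.
\end{proof}

\section{Orthogonality to multiplicative functions}

\subsection{The set of eigenvalues}

Let $(Y,S)$ be a topological system. For $g\in C(Y)$ put
\[
\Phi_{g,H}(\alpha)=\sup_{y\in Y}\bigl|\E_{h\le H}\,g(S^hy)e(-h\alpha)\bigr|,\qquad\Phi_g(\alpha)=\inf_H\Phi_{g,H}(\alpha).
\]
Each $\Phi_{g,H}$ is continuous, so $\Phi_g$ is upper semicontinuous. The sequence $H\Phi_{g,H}(\alpha)$ is subadditive, so the infimum is also the limit as $H\to\infty$. Summation by parts gives
\begin{equation}\label{eq:cob}
\Phi_{g-g\circ S}(\alpha)=|1-e(\alpha)|\,\Phi_g(\alpha).
\end{equation}

\begin{lemma}\label{lem:eig}
Let $\mathcal D$ be a countable dense subset of $C(Y)$. Then
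\[
\Eig(Y,S)=\bigcup_{g\in\mathcal D}\{\alpha:\Phi_g(\alpha)>0\}.
\]
In particular, $\Eig(Y,S)$ is an $F_\sigma$ set.
\end{lemma}

\begin{proof}
Let $\nu$ be ergodic and let $\phi$ be an eigenfunction of modulus one with eigenvalue $\alpha$. Some $g\in\mathcal D$ satisfies $\int g\overline\phi\,d\nu\neq0$. For every $H$, invariance gives
\[
\Bigl|\int g\overline\phi\,d\nu\Bigr|=\Bigl|\int\overline{\phi(y)}\,\E_{h\le H}\,g(S^hy)e(-h\alpha)\,d\nu(y)\Bigr|\le\Phi_{g,H}(\alpha),
\]
so $\Phi_g(\alpha)>0$.

Conversely, suppose that $\Phi_g(\alpha)>0$. Choose $y_H\in Y$ and $z_H\in\mathbb S^1$ such that $z_H\,\E_{h\le H}\,g(S^hy_H)e(-h\alpha)\ge\Phi_g(\alpha)$. A limit point of the measures $\E_{h\le H}\delta_{(S^hy_H,\,z_He(-h\alpha))}$ is invariant under $(y,z)\mapsto(Sy,e(-\alpha)z)$ and gives $g(y)z$ a nonzero integral. One of its ergodic components has the same two properties. The projection of that component to $Y$ is ergodic, and the conditional expectation of $\overline z$ given $y$ is a nonzero eigenfunction with eigenvalue $\alpha$.
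\end{proof}

\subsection{Sufficiency}

We first prove a statement about joinings. The null set in it is allowed to depend on the measure.

\begin{proposition}\label{prop:joining}
Let $(\Omega,\mu,T)$ be a Furstenberg system and let $(Y,\nu,S)$ have zero entropy. Suppose that a Borel null set $E$ contains the eigenvalues of almost every ergodic component of $\nu$. Let $F\in L^\infty(\mu)$ and $g\in L^\infty(\nu)$, and assume one of the following.
\begin{enumerate}[(a)]
\item $F\perp\Krat$.
\item $\E_\nu(g\mid\mathcal I)=0$, and almost every ergodic component of $\nu$ has no nonzero rational eigenvalue.
\end{enumerate}
Then $\E_\lambda(F\otimes g\mid\mathcal I)=0$ for every joining $\lambda$ of the two systems.
\end{proposition}

\begin{proof}
Take $\rho$ and $\pi$ from Corollary \ref{cor:factor}. The relatively independent product over $\Omega$ lifts $\lambda$ to a joining $\lambda'$ of $\rho$ and $\nu$. Let $\lambda'=\int\lambda'_z\,dz$ be its ergodic decomposition. The marginals $\rho_z$ and $\nu_z$ of $\lambda'_z$ are ergodic and integrate to $\rho$ and $\nu$. By uniqueness of the ergodic decomposition, they have almost surely every property that almost all components of $\rho$ and $\nu$ have.

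Thus, for almost every $z$, the measure $\nu_z$ has zero entropy and its eigenvalues lie in $E$. By (S3) and Theorem \ref{thm:FHstructure}, $\rho_z$ is nil-Bernoulli. The set $E\setminus\Q$ is thin, so by Theorem \ref{thm:AP}, (S2) and (S3), $\rho_z$ has no eigenvalue in it. Hence $\rho_z$ and $\nu_z$ have no common irrational eigenvalue.

In case (a), $\sigma_{F\circ\pi}^\rho=\sigma_F^\mu$ gives no mass to the rationals. By (S2), $F\circ\pi$ is orthogonal to $\Krat$ in $L^2(\rho_z)$ for almost every $z$, and Theorem \ref{thm:FHdisjoint}(a) applies. In case (b), Theorem \ref{thm:FHdisjoint}(b) gives $\lambda'_z=\rho_z\times\nu_z$, while $\int g\,d\nu_z=0$. In both cases $\int(F\circ\pi)\otimes g\,d\lambda'_z=0$ for almost every $z$. So the ergodic averages of $(F\circ\pi)\otimes g$ tend to zero in $L^1(\lambda')$. Equivalently, those of $F\otimes g$ tend to zero in $L^1(\lambda)$.
\end{proof}

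\begin{lemma}\label{lem:corr}
Let $F\in C(\Omega)$, $a(n)=F(T^n\omega_f)$ and $g\in C(Y)$. Suppose that $\E_\lambda(F\otimes g\mid\mathcal I)=0$ whenever $\lambda$ is a joining of a Furstenberg system of $f_1,\dots,f_\ell$ with an invariant measure on $Y$. Then $a$ is locally orthogonal to $g$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $\varepsilon>0$, $H_k\to\infty$, $N_k$ with $\log N_k\ge kH_k$, and points $y_{k,n}\in Y$ such that
\[
\lE_{n\le N_k}\bigl|\E_{h\le H_k}\,a(n+h)g(S^hy_{k,n})\bigr|\ge\varepsilon .
\]
Let $\lambda$ be a limit point of
\[
\lambda_k=\lE_{n\le N_k}\E_{h\le H_k}\,\delta_{(T^{n+h}\omega_f,\,S^hy_{k,n})}.
\]
It is $T\times S$-invariant. The first marginal of $\lambda_k$ is within $O(H_k/\log N_k)$ of $\lE_{n\le N_k}\delta_{T^n\omega_f}$ in total variation, so the first marginal of $\lambda$ defines a Furstenberg system.

Fix $L$ and put $A_L=\E_{l\le L}(T\times S)^l(F\otimes g)$. Replacing $F\otimes g$ by $A_L$ changes an average along an orbit segment of length $H_k$ by $O(L/H_k)$. Hence $\int|A_L|\,d\lambda_k\ge\varepsilon-O(L/H_k)$, and so $\int|A_L|\,d\lambda\ge\varepsilon$. By the mean ergodic theorem this contradicts the hypothesis as $L\to\infty$.
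\end{proof}

\subsection{Necessity}

For a multiplicative function $f$ and $g\in C(Y)$ write
\[
M_{f,g,H}(n)=\sup_{y\in Y}\bigl|\E_{h\le H}\,f(n+h)g(S^hy)\bigr|.
\]
Each of the three conditions in Theorem \ref{thm:B}(iii) is detected by a different function. The first one is the construction of \cite{MRT}, whose local linear behavior was analyzed in \cite{GLR,FLR}. We prove the property we need.

\begin{lemma}\label{lem:MRT}
There is a completely multiplicative $f\colon\N\to\mathbb S^1$ such that, for all $(Y,S)$, $g\in C(Y)$ and $H\in\N$,
\[
\limsup_{N\to\infty}\lE_{n\le N}M_{f,g,H}(n)\ge\frac12\int_\T\Phi_g\,dm_\T .
\]
\end{lemma}

\begin{proof}
Put $N_0=1$ and suppose that $f(p)$ is defined for $p\le N_{k-1}$. By Kronecker's theorem there is a real $t_k>N_{k-1}+k$ with $|f(p)-p^{it_k}|\le1/(kN_{k-1})$ for all these $p$. Put $N_k=\lfloor t_k\rfloor$ and $f(p)=p^{it_k}$ for $N_{k-1}<p\le N_k$. If $v_p$ is the $p$-adic valuation, then $\lE_{n\le N}v_p(n)\le1/(p-1)$. Therefore
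\begin{equation}\label{eq:pretend}
\lE_{n\le N_k}|f(n)-n^{it_k}|\le\frac1{kN_{k-1}}\sum_{p\le N_{k-1}}\frac1{p-1}\le\frac1k .
\end{equation}

Fix $H$ and write $t=t_k$. For $h\le H$ we have $(n+h)^{it}=n^{it}e^{iht/n}+O(H^2t/n^2)$, and $\sum_{n>\sqrt t}t/n^3=O(1)$. Together with \eqref{eq:pretend}, this gives
\begin{equation}\label{eq:lower}
\lE_{n\le N_k}M_{f,g,H}(n)\ge\frac1{\log t}\sum_{\sqrt t<n\le t}\frac1n\,\Phi_{g,H}\Bigl(-\frac t{2\pi n}\Bigr)-o(1)
\end{equation}
as $k\to\infty$. For an integer $j\ne0$, the derivative of $x\mapsto e^{ijt/x}/x$ is $O_j(x^{-2}+tx^{-3})$. Comparing the sum with an integral and substituting $u=t/x$, we find
\[
\sum_{\sqrt t<n\le t}\frac{e^{ijt/n}}n=\int_1^{\sqrt t}\frac{e^{iju}}u\,du+O_j(1)=O_j(1).
\]
For $j=0$ the sum is $\frac12\log t+O(1)$. By Weyl's criterion and the continuity of $\Phi_{g,H}$, the right side of \eqref{eq:lower} tends to $\frac12\int\Phi_{g,H}\,dm_\T$, which is at least $\frac12\int\Phi_g\,dm_\T$.
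\end{proof}

\begin{proposition}\label{prop:necessity}
Condition (i) of Theorem \ref{thm:B} implies condition (iii).
\end{proposition}

\begin{proof}
Assume (i), and note that every coboundary $g-g\circ S$ is centered.

\emph{Measure zero.} Suppose that $m_\T(\Eig(Y,S))>0$. By Lemma \ref{lem:eig} and \eqref{eq:cob}, some coboundary $g$ has $\int\Phi_g\,dm_\T>0$. Lemma \ref{lem:MRT} then contradicts (i).

\emph{Rational eigenvalues.} Suppose that $\Eig(Y,S)$ contains a nonzero rational. The set is closed under multiplication by integers, so it contains $-1/q$ for some prime $q$. By Lemma \ref{lem:eig} and \eqref{eq:cob}, some coboundary $g$ has $\Phi_g(-1/q)>0$. The function $f(n)=\mathbf 1_{q\nmid n}$ is completely multiplicative, and $\E_{n\le q}f(n+h)e(-n/q)=-e(h/q)/q$. So for every $H$,
\[
\lim_{N\to\infty}\lE_{n\le N}M_{f,g,H}(n)=\E_{n\le q}M_{f,g,H}(n)\ge\frac1q\,\Phi_{g,H}(-1/q)\ge\frac1q\,\Phi_g(-1/q),
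\]
contradicting (i).

\emph{Entropy.} Suppose that the topological entropy is positive. By the variational principle and Sinai's theorem, there are an ergodic measure $\nu$ and a set $B\subseteq Y$, with $\beta=\nu(B)\in(0,\frac12]$, such that the sets $S^{-h}B$ are independent. Let $y$ have law $\nu$. Let $(u_h)_{h\in\Z}$ be independent uniform variables in $[0,1]$, independent of $y$, and define $\kappa$ by $\beta+(1-\beta)\kappa=\frac12$. Set $\omega_h=1$ if $S^hy\in B$ or $u_h\le\kappa$, and $\omega_h=-1$ otherwise. The $\omega_h$ are independent uniform signs, the law $\lambda$ of $(\omega,y)$ is invariant, and
\[
\int\omega_0\mathbf 1_B(y)\,d\lambda=\beta,\qquad\int\omega_0\mathbf 1_B(Sy)\,d\lambda=0 .
\]
Choose $g_0\in C(Y)$ with $\|g_0-\mathbf 1_B\|_{L^1(\nu)}\le\beta/4$ and put $g=g_0-g_0\circ S$. By invariance, for every $H$,
\[
\frac\beta2\le\Bigl|\int\omega_0\,g(y)\,d\lambda\Bigr|\le\int\sup_{y'\in Y}\bigl|\E_{h\le H}\,\omega_h\,g(S^hy')\bigr|\,d\lambda .
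\]
Fish \cite{Fish} proved that there is a completely multiplicative $f\colon\N\to\{\pm1\}$ in which every sign pattern of length $H$ has density $2^{-H}$, for all $H$. For this $f$ the last integral equals $\lim_N\lE_{n\le N}M_{f,g,H}(n)$, again contradicting (i).
\end{proof}

We can now finish the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Clearly (ii) implies (i), and (i) implies (iii) by Proposition \ref{prop:necessity}. Assume (iii). A shifted product has the form $F(T^n\omega_f)$ with $F\in C(\Omega)$. If $g$ is centered, every invariant measure on $Y$ satisfies the hypotheses of Proposition \ref{prop:joining}(b) with $E=\Eig(Y,S)$. Lemma \ref{lem:corr} gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sarnak}]
For strongly aperiodic $f$, Tao \cite[Corollary 1.5]{Tao} proved that $\lE_{n\le N}f(n+h)\overline{f(n)}\to0$ for all $h\ne0$. So, in every Furstenberg system of $f$, the spectral measure of $F(\omega)=\omega(0)$ is a multiple of $m_\T$, and $F\perp\Krat$. Apply Proposition \ref{prop:joining}(a) and Lemma \ref{lem:corr}.
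\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
On $Y=C\times\T^t$ let
\[
S(\alpha,y_1,\dots,y_t)=(\alpha,\ y_1+t!\,\alpha,\ y_2+y_1,\ \dots,\ y_t+y_{t-1}),
\]
and let $g=e(y_t)$. The sequences $g(S^hy)$, $y\in Y$, are exactly the phases $e(\alpha h^t+Q(h))$ in the statement. Each $\alpha\in C$ is irrational, so the ergodic measures are the $\delta_\alpha\times m_{\T^t}$. They have zero entropy, they give $g$ integral zero, and their eigenvalues are the multiples of $t!\,\alpha$. Hence $\Eig(Y,S)=\bigcup_{k\in\Z}k\,t!\,C$ is a null set with no nonzero rational, and Theorem \ref{thm:B} applies.
\end{proof}

\begin{remark}
The local form \eqref{eq:LO} is essential in Theorem \ref{thm:B}. Restrict the map of Example \ref{ex:twist} to $C\times\T$, where $C$ is a closed set of irrationals of positive measure. Each orbit lies in an irrational rotation, so by Daboussi's theorem every multiplicative function is orthogonal to every centered function along every single orbit. However, $\Eig$ contains $C$, and so \eqref{eq:LO} fails for some centered $g$ and the function of Lemma \ref{lem:MRT}.
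\end{remark}

\end{document}
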